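\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Non-uniqueness for the two-dimensional MHD system]{Non-uniqueness of Leray--Hopf solutions to the two-dimensional magnetohydrodynamics system with fractional diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional magnetohydrodynamics system whose dissipation and diffusion are fractional Laplacians of powers $\alpha$ and $\beta$. Smooth solutions are known to be global if $\alpha\geq1$, $\beta>0$ and $\alpha+\beta\geq2$. We prove that below this line the system is ill-posed in the energy class. For all $1\leq\alpha<2$ and $0<\beta<2-\alpha$, there are arbitrarily small initial magnetic fields which, with the fluid at rest and no external force, give rise to uncountably many Leray--Hopf solutions. In particular, with the usual Laplacian dissipation and $\beta>0$, uniqueness holds for all finite-energy data if and only if $\beta\geq1$.
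\end{abstract}

\section{Introduction and statement of results}

Our subject is the generalized magnetohydrodynamics (MHD) system in $\R^2$,
\begin{equation}\label{mhd}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla\pi+\nu\Lambda^{2\alpha}u=0,\\
\partial_t b+(u\cdot\nabla)b-(b\cdot\nabla)u+\eta\Lambda^{2\beta}b=0,\\
\nabla\cdot u=\nabla\cdot b=0,\qquad (u,b)(x,0)=(u_0,b_0)(x).
\end{cases}
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field, $\pi$ the pressure, and $\Lambda=(-\Delta)^{1/2}$. For $\nu,\eta,\alpha,\beta>0$, a \emph{Leray--Hopf solution} is a distributional solution, weakly continuous in $L^2$, such that
\begin{equation}\label{energy}
\|(u,b)(t)\|_{L^2}^2+2\int_{t_0}^t\big(\nu\|\Lambda^\alpha u\|_{L^2}^2+\eta\|\Lambda^\beta b\|_{L^2}^2\big)\,dt'\leq\|(u,b)(t_0)\|_{L^2}^2
\end{equation}
for $t_0=0$, for almost every $t_0>0$, and for all $t>t_0$. The Galerkin method gives a global one for all divergence-free $L^2$ data. If $\alpha=\beta=1$, it is unique \cite{ST}, and the same proof applies whenever $\alpha,\beta\geq1$.

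A large literature asks how far $\alpha$ and $\beta$ can be lowered without losing well-posedness. Wu \cite{Wu} proved global regularity for $\alpha\geq1$, $\beta>0$, $\alpha+\beta\geq2$. Tran, Yu and Zhai \cite{TYZ} treated $\alpha\geq2$, $\beta=0$, among other cases. With zero dissipation, Yamazaki \cite{Y} reached $\beta>\frac32$, which was lowered to $\beta>1$ in \cite{CWY,JZ}. The case $\alpha>0$, $\beta=1$ is in \cite{FMMNZ}, and logarithmic improvements are in \cite{DYYZ}. None of these results enters the region $\beta<1$, $\alpha+\beta<2$.

Scaling suggests why. If $\alpha>\beta$, inertia is negligible at small scales. Without it, \eqref{mhd} is invariant under
\begin{equation*}
u_\lambda=\lambda^{2\beta-1}u(\lambda x,\lambda^{2\beta}t),\qquad b_\lambda=\lambda^{\alpha+\beta-1}b(\lambda x,\lambda^{2\beta}t).
\end{equation*}
The invariant Sobolev space for $b$ is $\dot H^{2-\alpha-\beta}$, so the energy is supercritical exactly when $\alpha+\beta<2$. It is natural to ask whether well-posedness really fails there, or whether some structure special to two dimensions has been overlooked.

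For the Navier--Stokes system, Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from an instability in similarity variables. This was carried out with a force in \cite{ABC}, following Vishik \cite{V}; for the unforced three-dimensional system see \cite{HWY,HQSZ}. In the plane, forced non-uniqueness is known for $\alpha<1$ \cite{AC,MS}, and it passes to \eqref{mhd} by setting $b=0$. Nothing of this kind is possible for $\alpha\geq1$, where the Navier--Stokes solution is unique. For the MHD system, Leray--Hopf non-uniqueness has been shown with a force in three dimensions \cite{XZ} and for dyadic models \cite{DF}. The non-unique solutions of \cite{D,MNY} lie outside the Leray--Hopf class.

We show that, without any force, the magnetic field destroys uniqueness in the whole supercritical range with $\alpha\geq1$ and $\beta>0$.

\begin{theorem}\label{t1}
Let $\nu,\eta>0$, $1\leq\alpha<2$, $0<\beta<2-\alpha$ and $0\leq s<2-\alpha-\beta$. There is a compactly supported, divergence-free $b_0\in H^s(\R^2)\cap C^\infty(\R^2\setminus\{0\})$, with arbitrarily small $H^s$-norm, such that \eqref{mhd} with data $(0,b_0)$ has uncountably many Leray--Hopf solutions. For some $T>0$ these solutions are pairwise distinct on $[0,T]$, satisfy \eqref{energy} with equality there, and obey
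\begin{equation*}
u,b\in C([0,T];L^2(\R^2)),\qquad \nabla u\in L^1(0,T;L^\infty(\R^2)).
\end{equation*}
\end{theorem}

\begin{theorem}\label{t2}
Let $\nu,\eta>0$, $1<\alpha<2$, $\frac12<\beta<1$ and $\alpha+\beta>2$. Then for all divergence-free $u_0,b_0\in L^2(\R^2)$, the Leray--Hopf solution to \eqref{mhd} is unique.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $\alpha=1$, Theorem \ref{t1} covers every $\beta\in(0,1)$, so the uniqueness theorem of \cite{ST} is sharp. Together, the two theorems show that $\beta=2-\alpha$ is the exact threshold for uniqueness when $1\leq\alpha<\frac32$. For $\frac32\leq\alpha<2$ we still obtain non-uniqueness up to the line of \cite{Wu}, but we do not prove uniqueness in the energy class just above it.
\item Theorem \ref{t1} reaches every supercritical $H^s$. It also shows that the condition $\nabla u\in L^1_tL^\infty_x$ on the velocity alone does not imply uniqueness.
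\item The use of an unstable mode in similarity variables comes from \cite{JS,V}, and making it dominant through a large amplitude comes from \cite{V,ABC}. Oscillating data whose quadratic stress acts on lower frequencies were used in \cite{CP}, in the spirit of convex integration. Our test for instability is a form of the energy principle of \cite{BFKK}. The new point is that the mean stress of a decaying magnetic oscillation can be an \emph{unstable equilibrium}. It then does the work of the force in \cite{V,ABC}.
\item Our data are singular at one point. We do not decide whether smooth solutions can blow up, either in this range or for $\nu=0$, $\beta=1$. The case $\beta=0$ is not covered.
\end{enumerate}
\end{remark}

Let us describe the construction. The initial field consists of thin radial spokes of alternating sign. Their mean stress is balanced by a pressure, so to leading order the fluid stays at rest, while diffusion erases the spokes inside a growing disc. The remaining spokes pull outward on this disc, and its boundary buckles. The averaged problem is self-similar, and the buckling is a growing mode in the time $\log t$ (Proposition \ref{p2}). The main work is to justify the averaging (Proposition \ref{p3}). When $\alpha=1$, perturbations at the wavelength of the spokes are also amplified. Each spoke lives for a limited time, however, so this amplification is bounded and can be absorbed by a weight.

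Section 2 collects notation and lemmas. The theorems are proved in Sections 3 and 4, and the lemmas in the Appendix.

\section{Preliminary}

We write $\|\cdot\|_m$ for the $L^m(\R^2)$-norm, $(r,\theta)$ for polar coordinates, $e=x/r$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$ and $(\dv G)_i=\partial_jG_{ij}$. For a vector field $v$, the matrix $\nabla^\perp v$ has rows $\nabla^\perp v_i$. Thus
\begin{equation*}
\dv\nabla^\perp v=0,\qquad \cof\nabla\xi=\nabla^\perp(\xi^\perp)=(\dv\xi)I-\nabla\xi^T .
\end{equation*}
If $S(r)$ is smooth, vanishes to infinite order at $0$ and decays like a power, and $Q(r)=\int_r^\infty S(r')\,dr'/r'$, then
\begin{equation}\label{radial}
\dv(S\,e\otimes e)=\nabla(S-Q),\qquad Q\cof\nabla\xi=r^{-1}S\,\xi^\perp\otimes e^\perp+\nabla^\perp(Q\xi^\perp).
\end{equation}
An odd field has mean zero on circles centered at the origin. Poincar\'e's inequality on these circles gives
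\begin{equation}\label{hardy}
\|\xi/r\|_m\lesssim\|\nabla\xi\|_m\qquad\text{if }\xi(-x)=-\xi(x).
\end{equation}

We denote by $\Delta_\lambda$ and $P_{\leq\lambda}$ the Littlewood--Paley projections to frequencies $\approx\lambda$ and $\lesssim\lambda$ (cf. \cite{BCD}), and by $\mathbb P$ the Leray projection. We set
\begin{equation*}
\T G=\nabla\Lambda^{-2\alpha}\mathbb P\dv G,
\end{equation*}
and write $G\equiv G'$ if $\mathbb P\dv(G-G')=0$.

The first lemma concerns the equation satisfied by a magnetic potential.

\begin{lemma}\label{l1}
Let $0<\beta<1$, $2\leq m<\infty$, $\dv u=0$, $u\in L^1_tL^\infty_x$ and $\int_0^T\|\nabla u\|_\infty\leq1$. Let $\partial_ta+u\cdot\nabla a+\Lambda^{2\beta}a=g$. Then for $0<t\leq T$:
\begin{enumerate}
\item[(i)] $\|\nabla^ia(t)\|_m\lesssim\|\nabla^ia(0)\|_m+\int_0^t\|\nabla^ig\|_m$ for $i=0,1$.
\item[(ii)] $\|\nabla a(t)\|_m\lesssim t^{-\frac1{2\beta}}\sup_{[t/2,t]}\|a\|_m+\int_{t/2}^t\|\nabla g\|_m$.
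\item[(iii)] If $g=0$, then $\|\Delta_\lambda\nabla a(t)\|_m\lesssim(\lambda^{2\beta}t)^{-1}\sup_{[t/2,t]}\|\nabla a\|_m$.
\item[(iv)] If $a(0)=0$, $W(x)\geq0$ and $W^m\in C^2_b$, then
\begin{equation*}
\|W\nabla a(t)\|_m\lesssim\int_0^t\|W\nabla g\|_m+\Big(\int_0^t\|u\cdot\nabla W^m\|_\infty+\|\Lambda^{2\beta}W^m\|_\infty\Big)^{\frac1m}\int_0^t\|\nabla g\|_m .
\end{equation*}
\end{enumerate}
\end{lemma}

The second lemma evaluates $\Lambda^{2\beta}$ on a modulated wave. It will matter that the error is linear in the modulation $\vartheta$.

\begin{lemma}\label{l2}
Let $0<\beta<1$, and let $f=\operatorname{Re}\sum_jW_je^{i\phi_j}$ be a finite sum in which the $W_j$ have disjoint compact supports. Let $B_0,k>0$, and let $0\leq\vartheta(x)\lesssim1$. Suppose that on the support of $W_j$,
\begin{equation*}
|W_j|\lesssim B_0,\quad|\nabla\phi_j|\approx k,\quad|\nabla^iW_j|\lesssim B_0k^i\vartheta,\quad|\nabla^{i+1}\phi_j|\lesssim k^{i+1}\vartheta\quad(1\leq i\leq3).
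\end{equation*}
Then $g=\Lambda^{2\beta}f-\operatorname{Re}\sum_j|\nabla\phi_j|^{2\beta}W_je^{i\phi_j}$ satisfies
\begin{equation*}
|g|+k^{-1}|\nabla g|\lesssim B_0k^{2\beta}\,\Phi_k*\vartheta,
\end{equation*}
where $\Phi_k=k^2\Phi(k\,\cdot)$ and $0\leq\Phi\in L^1$ depends only on $\beta$.
\end{lemma}

\begin{lemma}\label{l3}
Let $1\leq\alpha<2$, $1<q<p<\infty$ and $\iota=\frac2q-\frac2p-(2\alpha-2)>0$. Then
\begin{equation*}
\|\T G\|_p\lesssim\|G\|_p+\|G\|_q .
\end{equation*}
Let $\Omega\geq1$, $\Pi=P_{\leq\Omega}-P_{\leq1/\Omega}$, and let $\omega$ be a bounded Lipschitz function. Then
\begin{equation*}
\|\omega(I-\Pi)\T G\|_p\leq C\|\omega G\|_p+C_\omega(\Omega^{-1}+\Omega^{-\iota})(\|G\|_p+\|G\|_q),
\end{equation*}
where $C$ is independent of $\omega$, and both constants are independent of $\Omega$.
\end{lemma}

Finally, we recall a standard fact about semigroups.

\begin{lemma}[{cf. \cite[Sections IV.2 and V.3]{EN}}]\label{l4}
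Let $\mathcal A_1$ generate a strongly continuous semigroup with $\|e^{\tau\mathcal A_1}\|\lesssim e^{\ep'\tau}$, and let $\mathcal A-\mathcal A_1$ be compact. For $\ep>\ep'$, the spectrum of $\mathcal A$ in $\{\operatorname{Re}\lambda\geq\ep\}$ consists of finitely many eigenvalues, and the associated spectral projection $\mathsf P$ has finite rank. If none of them has real part $\ep$, then $\|e^{\tau\mathcal A}(I-\mathsf P)\|\lesssim e^{(\ep-\delta)\tau}$ for some $\delta>0$.
\end{lemma}

\section{Proof of Theorem 1.1}

Since $\alpha\neq\beta$, rescaling space and time reduces us to $\nu=\eta=1$. Fix $\mu>0$ so small that, with $\gamma=2\beta(1+\mu)$,
\begin{equation}\label{mu}
\mu<\beta,\qquad(1+\mu)(\beta+s)<2-\alpha,\qquad\tfrac\gamma2<1-\mu .
\end{equation}
In particular $2\alpha-2+\gamma<2$. Define $q>1$, and choose $m_0\in(1,2]$ and $\zeta>0$, by
\begin{equation*}
\tfrac2q=2\alpha-2+\tfrac\gamma2,\qquad m_0(2\alpha-2+\gamma)<2,\qquad 2\zeta=1-\tfrac1{m_0}.
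\end{equation*}
Next fix a small $\ep_0\leq\mu/(8\gamma)$ and then a large $p\geq\max\{2q,8/\gamma,4/\beta\}$. Both depend only on $\alpha,\beta,\mu,m_0$; the remaining conditions on them appear in the proof of Proposition \ref{p4}. The other parameters will be chosen in the order
\begin{equation*}
A,\quad \ep\in(\ep_0/2,\ep_0),\quad j_0,\quad\Gamma,\quad\Omega,\quad\rho,\quad K,\quad T .
\end{equation*}
Unless we say otherwise, constants may depend on the parameters up to $\ep$ but not on the later ones, and $C_\Gamma$ may depend on $\Gamma$ as well. We write $o(1)$ for a quantity that tends to $0$ as $t\to0$, uniformly in the unknowns, when all parameters are fixed.

\subsection*{The initial data}
For $j\geq j_0$ let $n_j=2j^2$ and $r_j=n_j^{-1/\mu}$. The interval $(r_{j+1},r_j)$ has length $\approx r_j/j$. Take cutoffs $0\leq\chi_j\leq1$ on this interval with $|\chi_j^{(i)}|\lesssim(j^{3/2}/r_j)^i$. We require that $\chi_j=0$ within distance $r_jj^{-3/2}$ of the endpoints, and $\chi_j=1$ beyond twice that distance. Set
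\begin{equation}\label{data}
b_0=\nabla^\perp a_0,\qquad a_0=\sum_{j\geq j_0}\chi_j(r)\sqrt{2A}\,r^{2+\mu-\alpha-\frac\gamma2}\cos(n_j\theta).
\end{equation}
The function $a_0$ is even. Where $r\approx\ell$, the field $b_0$ has size $\ell^{1-\alpha-\gamma/2}$ and frequency $\ell^{-1-\mu}$. This part of $b_0$ therefore has $H^s$-norm $\lesssim\ell^{2-\alpha-(1+\mu)(\beta+s)}$. Summing over dyadic $\ell$, we find $b_0\in H^s\cap L^{2m_0}$, and $\|b_0\|_{H^s}\to0$ as $j_0\to\infty$.

The oscillation at radius $r$ decays at the rate $\kappa=r^{-\gamma}$. We thus expect the mean of $b\otimes b$ to be $S\,e\otimes e$, where
\begin{equation*}
S=A\,r^{2-2\alpha}\kappa\,e^{-2\kappa t}.
\end{equation*}
This is self-similar in $z=x/R$, where $R=R(t)=t^{1/\gamma}$. For a function at time $t$ we write $|f|_m=R^{-2/m}\|f\|_m$, which is its $L^m$-norm in $z$.

\subsection*{The averaged linear problem}
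For an odd, divergence-free $u$ put
\begin{equation*}
\xi=\int_0^tu\,dt',\qquad E=\nabla\xi,\qquad M=\frac1t\int_0^te\cdot Ee\,dt',
\end{equation*}
\begin{equation}\label{G}
G[u]=S\big(Ee\otimes e+E^T+r^{-1}\xi^\perp\otimes e^\perp-4\beta\kappa tM\,e\otimes e\big).
\end{equation}
We will see that $G[u]$ is the linear response of the magnetic stress to $u$. Let $\Lo u$ be the odd, divergence-free field with $\nabla\Lo u=\T G[u]$.

Introduce
\begin{equation*}
B=r^{1-\alpha-\frac\gamma2}e^{-\kappa t/4},\qquad\hat S=\kappa e^{-\kappa t/8},\qquad\omega=\exp\Big(-\Gamma\int_0^t\hat S\,dt'\Big).
\end{equation*}
The weight $\omega$ is a smooth function of $z$ with values in $[e^{-8\Gamma},1]$. For every $n$,
\begin{equation}\label{BS}
R^{2\alpha-2}B(x,t)B(x,0)(1+\kappa t)^n\lesssim_n\hat S(x,t).
\end{equation}

The \emph{profile} of a matrix field $w$ at time $t$ is the function $z\mapsto t^{1-\ep}w(Rz,t)$. For velocity gradients we use the norm
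\begin{equation*}
\|w\|_*=\sup_{0<t\leq T}t^{1-\ep}|\omega w|_p ,
\end{equation*}
and we let $\Y$ be the space of odd, divergence-free $u$ with $\|u\|_\Y=\|\nabla u\|_*<\infty$. For stresses at time $t$ we use
\begin{equation*}
[G]_0=t^{1-\ep}R^{2\alpha-2}|\omega G|_p,\qquad[G]_1=t^{1-\ep}R^{2\alpha-2}\big(|\langle z\rangle^{\gamma/4}G|_p+|G|_q\big).
\end{equation*}

The purpose of the weight is the following inequality. Since $\hat S$ decreases in time, for $t'<t$ we have
\begin{equation*}
\hat S(t)\frac{\omega(t)}{\omega(t')}\leq\hat S(t)e^{-\Gamma(t-t')\hat S(t)}\leq\Big(\frac{\hat S(t)}{\Gamma(t-t')}\Big)^{1/2}.
\end{equation*}
Hence, for every set $D\subset\R^2$,
\begin{equation}\label{volterra}
t^{1-\ep}R^{-2/p}\int_0^t\|1_D\,\omega(t)\hat S(t)w(t')\|_p\,dt'\lesssim\Gamma^{-1/2}\sup_D\big(t\hat S(t)\big)^{1/2}\,\|w\|_* .
\end{equation}

From now on $\Pi$ is the operator of Lemma \ref{l3} acting in the variable $z$, and $\Lo_1=(I-\Pi)\Lo$. Note that $\iota\geq\gamma/4$ in that lemma.

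\begin{proposition}\label{p1}
Let $A,T>0$ and $\ep\in(0,1)$ be arbitrary. Then $[G[u]]_1\leq C_\Gamma\|u\|_\Y$, and the profiles of $\Pi\T H$ with $[H]_1\leq1$ form a precompact subset of $L^p$. If $\Gamma$ is large, and $\Omega$ is large depending on $\Gamma$, then
\begin{equation*}
\|\Lo_1u\|_\Y\leq\tfrac12\|u\|_\Y .
\end{equation*}
These choices do not depend on $T$.
\end{proposition}

\begin{proof}
We have $|E|_p+|M|_p\leq C_\Gamma t^\ep\|u\|_\Y$. The first bound then follows from \eqref{hardy}, H\"older's inequality and the decay $|z|^{2-2\alpha-\gamma}$ of $S$. The operator $\Pi\T$ is a convolution with a Schwartz function, and $[H]_1$ contains a growing weight. This gives the precompactness.

Let $G_1$ be the third term of \eqref{G}, and $G_0=G[u]-G_1$. By \eqref{BS},
\begin{equation*}
R^{2\alpha-2}|G_0|\lesssim\hat S\int_0^t|\nabla u|\,dt',
\end{equation*}
so that $[G_0]_0\lesssim\Gamma^{-1/2}\|u\|_\Y$ by \eqref{volterra}. Lemma \ref{l3} now yields
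\begin{equation*}
\|(I-\Pi)\T G_0\|_*\leq(C\Gamma^{-1/2}+C_\Gamma\Omega^{-\gamma/4})\|u\|_\Y .
\end{equation*}
In the variable $z$, the map $\nabla\xi\mapsto G_1$ is compact from $L^p$ to $L^p\cap L^q$, by Morrey's inequality, \eqref{hardy} and the decay of $S$ at $0$ and $\infty$. Since $\Pi\to I$ strongly on $L^p$, the contribution of $G_1$ tends to zero in operator norm as $\Omega\to\infty$.
\end{proof}

We next show that the averaged problem is unstable.

\begin{proposition}\label{p2}
Let $A$ be large. For all but countably many $\ep\in(0,1)$ and all $T>0$, there are $u^\sharp\in\Y$ and a linear map $\mathcal R:\Y\to\Y$ such that
\begin{equation*}
\Lo u^\sharp=u^\sharp,\qquad\|u^\sharp\|_\Y=1,\qquad(I-\Lo)\mathcal R=I,\qquad\|\mathcal R\|\leq C_\Gamma .
\end{equation*}
On bounded sets, $\Lo$ and $\mathcal R$ preserve weak $L^p$-convergence of the gradients at every time.
\end{proposition}

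\begin{proof}
Regard $\mathsf W=(E,M)$ as a function of $z$ and $\tau=\log t$. It takes values in $\mathcal V\times L^p_{\rm even}$, where $\mathcal V\subset L^p$ is the space of gradients of odd, divergence-free fields. We have
\begin{equation*}
\partial_\tau\mathsf W=\mathcal D\mathsf W+(t\nabla u,0),\qquad\mathcal D(E,M)=\big(\gamma^{-1}z\cdot\nabla E,\ \gamma^{-1}z\cdot\nabla M-M+e\cdot Ee\big),
\end{equation*}
and $e^{\tau\mathcal D}$ is a bounded semigroup. Moreover $t\nabla\Lo u=A\,\mathcal C\mathsf W$, where $\mathcal C$ is a bounded operator independent of $\tau$ and $A$. Thus the equation $u=\Lo u+f$ becomes
\begin{equation}\label{evol}
\partial_\tau\mathsf W=\mathcal A\mathsf W+(t\nabla f,0),\qquad\mathcal A\mathsf W=\mathcal D\mathsf W+(A\,\mathcal C\mathsf W,0).
\end{equation}

\emph{Step 1: Lemma \ref{l4} applies with any $\ep'\in(0,1)$.} Take $\Gamma,\Omega$ from Proposition \ref{p1} with $\ep'$ in place of $\ep$. Define $\mathcal A_1$ by replacing $\mathcal C$ with $(I-\Pi)\mathcal C$. Then $\mathcal A-\mathcal A_1$ is compact. Given $\mathsf W=e^{\tau\mathcal A_1}\mathsf W_0$, define $u$ by $t\nabla u=A(I-\Pi)\mathcal C\mathsf W$ for $\tau>0$ and $u=0$ for $\tau\leq0$. By Duhamel's formula, $\|t\nabla(u-\Lo_1u)\|_{L^p(dz)}\lesssim\|\mathsf W_0\|$ for $\tau>0$. Proposition \ref{p1} gives $\|\mathsf W(\tau)\|\lesssim e^{\ep'\tau}\|\mathsf W_0\|$.

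\emph{Step 2: a direction in which the energy decreases.} Let $S_1=A^{-1}S|_{t=1}$, and let $Q_1$ be the associated function in \eqref{radial}. Let $\mathcal H$ be the closure in $\dot H^\alpha$ of the odd, divergence-free $C_c^\infty$ fields. Put $p_0=2/(2-\alpha)$, so that $\|\nabla\xi\|_{p_0}\lesssim\|\xi\|_{\mathcal H}$. By \eqref{radial}, $\mathcal C(\nabla\xi,0)=\nabla\mathcal K\xi$, where
\begin{equation*}
\langle\mathcal K\xi,\varphi\rangle_{\mathcal H}=-\int S_1\,\partial_r\xi\cdot\partial_r\varphi-\int(S_1-Q_1)\tr(\nabla\xi\nabla\varphi).
\end{equation*}
As $S_1,Q_1\in L^{1/(\alpha-1)}$, the operator $\mathcal K$ is bounded and self-adjoint on $\mathcal H$. Its first part is non-positive. Its second part equals $\int(\xi\cdot\nabla\varphi)\cdot\nabla(S_1-Q_1)$, which is compact by \eqref{hardy} and Rellich's theorem. So the essential spectrum of $\mathcal K$ lies in $(-\infty,0]$.

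Take $\xi=\nabla^\perp(\chi(r)\,r\cos2\theta)$, where $\chi$ is a standard cutoff equal to $1$ on $[1/Z,Z]$ and supported in $[1/(2Z),2Z]$. On $[1/Z,Z]$ we have $\xi=he^\perp-h'e$ with $h=\cos2\theta$. There $\partial_r\xi=0$, and
\begin{equation*}
J(r):=\int_0^{2\pi}\xi^\perp\cdot\partial_\theta\xi\,d\theta=\int_0^{2\pi}h(h+h'')\,d\theta=-3\pi .
\end{equation*}
For all $r$, the quantity $J(r)$ is bounded uniformly in $Z$, and
\begin{equation*}
J(r)=2\int_{|x|<r}\det\nabla\xi=-\int_{|x|<r}\tr(\nabla\xi\nabla\xi).
\end{equation*}
Therefore, as $Z\to\infty$,
\begin{equation*}
\langle\mathcal K\xi,\xi\rangle_{\mathcal H}=-\int S_1|\partial_r\xi|^2-\int_0^\infty(S_1-Q_1)'J\,dr\longrightarrow3\pi Q_1(0)>0 .
\end{equation*}
It follows that the top of the spectrum of $\mathcal K$ is an eigenvalue $\lambda_1>0$ of finite multiplicity. The rest of the spectrum lies in $(-\infty,\lambda_2]$ for some $\lambda_2\in[0,\lambda_1)$.

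\emph{Step 3: growth for large $A$.} Let $\delta=(\lambda_1-\lambda_2)/8$. Approximating a basis of the top eigenspace, we find a finite-dimensional space of $C_c^\infty$ fields whose orthogonal projection $\mathsf Q$ satisfies
\begin{equation*}
\|(\mathcal K-\lambda_1)\mathsf Q\|\leq\delta,\qquad(I-\mathsf Q)\mathcal K(I-\mathsf Q)\leq\lambda_2+\delta .
\end{equation*}
Solve \eqref{evol} with $f=0$, starting from $M=0$ and a nonzero $\xi$ in the range of $\mathsf Q$. The operator $\mathcal A$ also generates a semigroup for $(\xi,M)\in\mathcal H\times L^{p_0}$. The two solutions agree, being given by the same Dyson series. On $\mathcal H$, the dilation part of $\mathcal A$ is a skew-adjoint operator minus $(2-\alpha)/\gamma$, and its commutator with $\mathsf Q$ is bounded.

Put $y_1=\|\mathsf Q\xi\|_{\mathcal H}$, $y_2=\|\xi-\mathsf Q\xi\|_{\mathcal H}$ and $y_3=\|M\|_{p_0}$. With $C$ independent of $A$,
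\begin{align*}
y_1'&\geq A\lambda_1y_1-(A\delta+C)(y_1+y_2)-CAy_3,\\
y_2'&\leq A\lambda_2y_2+(A\delta+C)(y_1+y_2)+CAy_3,\\
y_3'&\leq C(y_1+y_2).
\end{align*}
For large $A$ the cone $\{y_2\leq y_1,\ y_3\leq A^{-1/2}y_1\}$ is invariant, and in it $y_1'\geq\frac12A\lambda_1y_1\geq y_1$. Also $y_1\lesssim\|E\|_p$, because $\Lambda^{2\alpha-2}\nabla\varphi\in L^{p'}$ for $\varphi\in C^\infty_c$. Hence $\|e^{\tau\mathcal A}\|\gtrsim e^\tau$ on $\mathcal V\times L^p_{\rm even}$.

\emph{Step 4: conclusion.} Let $\ep\in(0,1)$ not be the real part of an eigenvalue, and take $\mathsf P$ from Lemma \ref{l4}. By Step 3, $\mathcal A$ has an eigenvalue with real part greater than $\ep$. The real or imaginary part of the corresponding exponential solution of \eqref{evol}, suitably normalized, gives $u^\sharp$.

For $f\in\Y$, let $\mathsf f=(t\nabla f,0)$ and
\begin{equation*}
\mathsf W(\tau)=\int_{-\infty}^\tau e^{(\tau-\tau')\mathcal A}(I-\mathsf P)\mathsf f\,d\tau'-\int_\tau^{\log T}e^{(\tau-\tau')\mathcal A}\mathsf P\mathsf f\,d\tau' .
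\end{equation*}
This solves \eqref{evol}, and $\|\mathsf W(\tau)\|\leq C_\Gamma e^{\ep\tau}\|f\|_\Y$. Define $\mathcal Rf$ by $t\nabla\mathcal Rf=A\,\mathcal C\mathsf W+t\nabla f$. Since $\mathsf W\to0$ as $\tau\to-\infty$, it is the pair $(E,M)$ associated with $\mathcal Rf$. Thus $\mathcal Rf=\Lo\mathcal Rf+f$. The last assertion follows by dominated convergence.
\end{proof}

We now fix $A$ and $\ep\in(\ep_0/2,\ep_0)$ as in Proposition \ref{p2}, and then a large $j_0$.

\subsection*{The nonlinear problem}
Given $K\geq1$ and $\rho\in(0,1)$, we call $u\in\Y$ \emph{admissible} if $\|u\|_\Y\leq K$ and
\begin{equation}\label{adm}
\begin{gathered}
\|u\|_\infty\leq t^{-1/2},\qquad\|\nabla u\|_\infty\leq t^{\frac{3\ep}4-1},\\
\nabla u=U+w,\qquad|U|+r|\nabla U|\leq Kt^{\ep-1},\qquad\|w\|_*\leq2\rho .
\end{gathered}
\end{equation}
For such $u$, let $a$ solve $\partial_ta+u\cdot\nabla a+\Lambda^{2\beta}a=0$ with $a(0)=a_0$. Then $b=\nabla^\perp a$ solves the second equation of \eqref{mhd}. It belongs to $C([0,T];L^2)\cap L^2(0,T;H^\beta)$ and is bounded in $L^{2m_0}$. We take $T$ so small that $Kt^\ep\leq t^{3\ep/4}$ and $\int_0^T\|\nabla u\|_\infty$ is small. Let $B_R=R^{1-\alpha}t^{-1/2}$.

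\begin{proposition}\label{p3}
For admissible $u$ we have $|b|_{2q}+|b|_{2p}\lesssim B_R$. Moreover $b\otimes b\equiv G[u]+H_1+H_2$, where $H_1$ and $H_2$ are even and
\begin{gather*}
[H_1]_0\leq C\Gamma^{-1/2}\rho+o(1),\qquad[H_1]_1\leq C_\Gamma\rho+o(1),\\
t^{1-\ep}R^{2\alpha-2}\big(|H_2|_p+|H_2|_q\big)=o(1).
\end{gather*}
\end{proposition}

\begin{proof}
For dyadic $\ell$, let $J_\ell=\{j\geq j_0:\ell/2<r_j\leq\ell\}$. By linearity $a=\sum a_\ell$, where $a_\ell(0)$ is the part of \eqref{data} with $j\in J_\ell$. Write
\begin{gather*}
k=\ell^{-1-\mu},\qquad N=k\ell,\qquad B_\ell=\ell^{1-\alpha-\frac\gamma2},\\
\lambda=\ell/R,\qquad D_\ell=\{\ell/8\leq r\leq2\ell\}.
\end{gather*}
For $j\in J_\ell$ we have $N\approx j^2$, $|\chi_j^{(i)}|\lesssim(kN^{-1/4})^i$, and $n_j/r=r^{-1-\mu}(1+O(N^{-1/2}))$ on the support of $\chi_j$.

\emph{Step 1: regularized flows.} Let $u_\ell$ be the mollification of $u$ by an even kernel at scale $1/k$. Let $X_\ell(y,t)=y+\xi_\ell(y,t)$ be its flow, and $F=\nabla X_\ell$. Put
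\begin{equation*}
w_\ell(x)=|1_{D_\ell}w|(x)+k\int_{|h|\leq1/k}|1_{D_\ell}w|(x+h)\frac{dh}{|h|}.
\end{equation*}
Subtracting the constant matrix $U(x)$ under the convolution, we get for $\ell/6\leq r\leq3\ell/2$
\begin{equation}\label{moll}
k|u-u_\ell|+|\nabla u-\nabla u_\ell|+|\nabla u_\ell-U|+\sum_{i=2}^4k^{1-i}|\nabla^iu_\ell|\lesssim w_\ell+\frac{Kt^{\ep-1}}N .
\end{equation}
For $\ell/4\leq|y|\leq\ell$ define
\begin{equation*}
\vartheta_\ell(y,t)=N^{-1/4}+Kt^{3\ep/2}+\int_0^tw_\ell(X_\ell(y,t'),t')\,dt' .
\end{equation*}
Extend it by zero, and set $\tilde\vartheta_\ell=\vartheta_\ell\circ X_\ell^{-1}$. Since $|w|\lesssim t^{3\ep/4-1}$, we have $\vartheta_\ell\lesssim1$.

Let $E^U=\int_0^tU$ and $M^U=t^{-1}\int_0^te\cdot E^Ue$. Differentiate the flow equation, and use $u_\ell(0)=0$, \eqref{adm} and \eqref{moll}. For $\ell/4\leq|y|\leq\ell$ this gives
\begin{equation}\label{flow}
\begin{gathered}
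\ell^{-1}|\xi_\ell|+|\nabla\xi_\ell|\lesssim t^{3\ep/4},\\
\ell^{-1}|\xi_\ell-\xi|+|\nabla\xi_\ell-E^U|+\sum_{i=2}^4k^{1-i}|\nabla^i\xi_\ell|\lesssim\vartheta_\ell .
\end{gathered}
\end{equation}
Also, $X_\ell$ differs from the flow of $u$ by $O(1/k)$, whereas neighboring supports of the $\chi_j$ are separated by $\gtrsim N^{1/4}/k$. So, for large $j_0$, the sets $X_\ell(\operatorname{supp}\chi_j)$, $j\in J_\ell$, are pairwise disjoint as $j$ and $\ell$ vary.

We record the size of $\vartheta_\ell$. Let
\begin{equation*}
\Theta_{\ell,m}=N^{-1/4}+Kt^{3\ep/2}+\ell^{-2/m}\int_0^t\|1_{D_\ell}w\|_m\,dt' .
\end{equation*}
The flows preserve measure, so $\|\tilde\vartheta_\ell\|_m\lesssim\ell^{2/m}\Theta_{\ell,m}$. Since $N^{-1/4}\leq t^{2\ep}\lambda^{\mu/4}$,
\begin{align}
\Theta_{\ell,m}&\lesssim t^{2\ep}\lambda^{\mu/4}+t^{3\ep/4}&&\text{for all }m,\label{th1}\\
\Theta_{\ell,m}&\lesssim t^{2\ep}\lambda^{\mu/4}+Kt^{3\ep/2}+C_\Gamma\rho\,t^\ep\lambda^{-2/p}&&\text{for }m\leq p.\label{th2}
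\end{align}

\emph{Step 2: the approximate potential.} Define $\bar a_\ell=\tilde a_\ell\circ X_\ell^{-1}$, where
\begin{equation*}
\tilde a_\ell(y,t)=\sum_{j\in J_\ell}\chi_j\sqrt{2A}\,r^{2+\mu-\alpha-\frac\gamma2}\exp\Big(-\big(\tfrac{n_j}r\big)^{2\beta}\int_0^t|Fe|^{2\beta}\,dt'\Big)\cos(n_j\theta).
\end{equation*}
The exponential is at most $e^{-3\kappa t/4}$, while $B$ contains only $e^{-\kappa t/4}$. In the bounds below we may therefore absorb powers of $\kappa t$, and evaluate $B$ at either $y$ or $X_\ell(y,t)$.

The phases $\phi_j=(n_j\theta)\circ X_\ell^{-1}$ satisfy $|\nabla\phi_j|\circ X_\ell=(n_j/r)|Fe|$. Hence $\partial_t+u_\ell\cdot\nabla$ multiplies the $j$-th term of $\bar a_\ell$ by $-|\nabla\phi_j|^{2\beta}$. By \eqref{flow}, Lemma \ref{l2} applies to $\bar a_\ell$ with $\vartheta=\tilde\vartheta_\ell$ and $B_0=k^{-1}B_\ell e^{-t/(2\ell^\gamma)}$. Combining it with \eqref{moll}, we find that the residual $g_\ell=(\partial_t+u\cdot\nabla+\Lambda^{2\beta})\bar a_\ell$ obeys
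\begin{equation}\label{res}
k|g_\ell|+|\nabla g_\ell|\lesssim B_\ell e^{-t/(2\ell^\gamma)}\Big(w_\ell+\frac{Kt^{\ep-1}}N1_{D_\ell}+\ell^{-\gamma}\Phi_k*\tilde\vartheta_\ell\Big).
\end{equation}

The error $d_\ell=a_\ell-\bar a_\ell$ vanishes at $t=0$. By Lemma \ref{l1}(i),
\begin{equation*}
k\|d_\ell\|_m+\|\nabla d_\ell\|_m\lesssim B_\ell\ell^{2/m}\Theta_{\ell,m}.
\end{equation*}
When $t\geq\ell^\gamma$, Lemma \ref{l1}(ii) improves the bound on $\nabla d_\ell$ by the factor $t^{-1/(2\beta)}k^{-1}=\lambda^{1+\mu}$. Thus
\begin{equation}\label{dl}
|\nabla d_\ell|_m\lesssim B_R\,\Theta_{\ell,m}\,\lambda^{\frac2m+1-\alpha-\frac\gamma2}\min\{1,\lambda^{1+\mu}\}.
\end{equation}

Let $m\geq2q$, and insert \eqref{th1} or \eqref{th2}. For $\lambda\geq1$ the total power of $\lambda$ is at most $-\gamma/4+\mu/4<-\gamma/8$. For $\lambda\leq1$ it is at least $2+\mu-\alpha-\gamma/2>\mu$. The sums over $\ell$ therefore converge geometrically, and $d=\sum d_\ell$ satisfies
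\begin{equation}\label{d}
|\nabla d|_{2q}+|\nabla d|_{2p}\lesssim B_Rt^{3\ep/4},\qquad|\nabla d|_{2q}+|\nabla d|_{p}\leq B_Rt^\ep(C_\Gamma\rho+o(1)).
\end{equation}
Write $b=\bar b+\nabla^\perp d$, with $\bar b=\sum\bar b_\ell$ and $\bar b_\ell=\nabla^\perp\bar a_\ell$. The supports are disjoint, so $|\bar b|\lesssim B$ and $\bar b\otimes\bar b=\sum\bar b_\ell\otimes\bar b_\ell$. The bound on $b$ follows. We take $H_2=\nabla^\perp d\otimes\nabla^\perp d$, which satisfies the claim by \eqref{d}.

\emph{Step 3: the stress of $\bar b_\ell$.} We have $\bar b_\ell\circ X_\ell=F\nabla^\perp\tilde a_\ell$. For any tensor $H(y)$ and any test field $\varphi$,
\begin{equation*}
\int(HF^T)\circ X_\ell^{-1}:\nabla\varphi\,dx=\int H:\nabla(\varphi\circ X_\ell)\,dy .
\end{equation*}
Write $H\sim H'$ if these integrals agree for all divergence-free $\varphi$. Divergence-free tensors are $\sim0$. So are scalar multiples of $\cof F$, because $\cof F:\nabla(\varphi\circ X_\ell)=(\dv\varphi)\circ X_\ell$.

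The tensor corresponding to $\bar b_\ell\otimes\bar b_\ell$ is $F\nabla^\perp\tilde a_\ell\otimes\nabla^\perp\tilde a_\ell$. Up to $O(\vartheta_\ell B)$, only the derivative of the cosine contributes to $\nabla^\perp\tilde a_\ell$. Expanding $|Fe|^{2\beta}$ by means of \eqref{flow}, we obtain
\begin{equation}\label{lag}
F\nabla^\perp\tilde a_\ell\otimes\nabla^\perp\tilde a_\ell=\sum_{j\in J_\ell}\chi_j^2S\,(1-\cos2n_j\theta)\,V\otimes e+O(\vartheta_\ell B^2),
\end{equation}
where
\begin{equation*}
V=e+E^Ue-4\beta\kappa tM^Ue,\qquad|V|+r|\nabla V|\lesssim1+\kappa t .
\end{equation*}

For the oscillating terms we use $\cos(2n_j\theta)\,e=-\frac r{2n_j}\nabla^\perp\sin(2n_j\theta)$. It gives
\begin{equation*}
\chi_j^2S\cos(2n_j\theta)\,V\otimes e\ \sim\ \frac{\sin(2n_j\theta)}{2n_j}\nabla^\perp(r\chi_j^2SV)=O(N^{-1/4}B^2).
\end{equation*}

For the mean, let $\chi_\ell^2=\sum_{j\in J_\ell}\chi_j^2$ and $S_\ell=\chi_\ell^2S$, and let $Q_\ell$ be associated with $S_\ell$. By \eqref{radial},
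\begin{align*}
S_\ell\,e\otimes e&\sim(S_\ell-Q_\ell)(I-\cof F)=-(S_\ell-Q_\ell)\cof\nabla\xi_\ell\\
&\sim-S_\ell\cof\nabla\xi_\ell+r^{-1}S_\ell\,\xi_\ell^\perp\otimes e^\perp .
\end{align*}
Since $\det F=1$, we have $\dv\xi_\ell=O(t^{3\ep/2})$. Hence $-\cof\nabla\xi_\ell=(E^U)^T+O(\vartheta_\ell)$.

Let $G'$ be the expression \eqref{G} with $E^U,M^U$ in place of $E,M$, and with $\xi$ unchanged. We have shown that \eqref{lag} is $\sim\chi_\ell^2G'+O(\vartheta_\ell B^2)$. Furthermore $|G'|+r|\nabla G'|\lesssim t^{3\ep/4}B^2$. So multiplying $G'$ by $F^T$ and composing it with $X_\ell^{-1}$ changes it by $O(t^{3\ep/2}B^2)$. Summing over $\ell$, we conclude that
\begin{equation*}
\bar b\otimes\bar b\equiv\chi^2G'+\sum_\ell O(\tilde\vartheta_\ell B^2),\qquad\chi^2=\sum_\ell\chi_\ell^2\circ X_\ell^{-1}.
\end{equation*}
Accordingly we define
\begin{equation}\label{H1}
H_1=(\chi^2-1)G'+(G'-G[u])+\sum_\ell O(\tilde\vartheta_\ell B^2)+\big(\bar b\otimes\nabla^\perp d+\nabla^\perp d\otimes\bar b\big).
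\end{equation}
All these terms are even.

\emph{Step 4: estimates of $H_1$.} By Morrey's inequality, $|G'|\leq C_\Gamma Kt^\ep B^2(1+|z|^{-2/p})$. On any fixed annulus in $z$, the measure of $\{\chi^2\neq1\}$ tends to $0$ with $t$. So the first term of \eqref{H1} is $o(1)$ in both norms, by dominated convergence.

The second term is $O(B^2\int_0^t|w|)$. It satisfies both bounds, by \eqref{BS}, \eqref{volterra} and H\"older's inequality.

For the third term, \eqref{th2} gives
\begin{equation*}
[\tilde\vartheta_\ell B^2]_1\lesssim t^{-\ep}\Theta_{\ell,p}\min\{\lambda^{-\gamma/2},\lambda\}.
\end{equation*}
For the fourth we use \eqref{d}, together with $|B|_{2q}\lesssim B_R$ and $\langle z\rangle^{\gamma/4}B\lesssim B_R$. This proves the bound on $[H_1]_1$.

It remains to bound the last two terms in $[\,\cdot\,]_0$. The sums over $\ell$ converge geometrically. We can therefore choose $Z=Z(\Gamma)$ such that the terms with $\lambda\notin[1/Z,Z]$ contribute at most $\Gamma^{-1/2}\rho+o(1)$.

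Fix $t$ and $\lambda\in[1/Z,Z]$. Let $W=\omega(t)B(t)/B_R$. This is a fixed, smooth, uniformly continuous function of $z$, with $W^p\in C_b^2$ and $|z||\nabla_zW^p|$ bounded. Since $|u|\leq r\|\nabla u\|_\infty$,
\begin{equation*}
\int_0^t\big(\|u\cdot\nabla W^p\|_\infty+\|\Lambda^{2\beta}W^p\|_\infty\big)\,dt'\leq C_\Gamma(t^{3\ep/4}+tR^{-2\beta})=o(1).
\end{equation*}
Lemma \ref{l1}(iv) and \eqref{res} give
\begin{equation*}
|W\nabla d_\ell|_p\lesssim R^{-2/p}\int_0^t\|W\nabla g_\ell(t')\|_p\,dt'+o(1)\,t^\ep B_R .
\end{equation*}

Apart from terms of size $o(1)t^\ep$ after time integration, $\tilde\vartheta_\ell$ and the bracket in \eqref{res} are built from $|1_{D_\ell}w|$ by time integrals and two kinds of operations. The first is convolution at the scale $1/k=o(R)$. The second is composition with measure-preserving maps that move the relevant points by $o(R)$. As $W$ is uniformly continuous in $z$, it can be moved inside each of these operations at the cost of $o(1)$ times the unweighted norm. Hence
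\begin{equation*}
|W\nabla d_\ell|_p+B_\ell|W\tilde\vartheta_\ell|_p\lesssim B_\ell(1+t\ell^{-\gamma})R^{-2/p}\int_0^t\|1_{D_\ell}Ww(t')\|_p\,dt'+o(1)\,t^\ep B_R .
\end{equation*}
On $D_\ell$ we have $B_\ell\approx B(x,0)$ and $\ell^{-\gamma}\approx\kappa$. So \eqref{BS} and \eqref{volterra} yield
\begin{equation*}
[B\nabla d_\ell]_0+[\tilde\vartheta_\ell B^2]_0\lesssim\Gamma^{-1/2}\rho\,\sup_{D_\ell}(t\hat S)^{1/2}+o(1).
\end{equation*}
Finally, $\sum_\ell\sup_{D_\ell}(t\hat S)^{1/2}\lesssim1$, independently of $Z$ and $\Gamma$. This proves the bound on $[H_1]_0$.
\end{proof}

We turn to the first equation of \eqref{mhd}, and show that inertia is negligible. Let $u$ be admissible, and let $v$ be odd and divergence-free with
\begin{equation}\label{v}
\|v\|_2\leq t^\zeta,\qquad\|\nabla v\|_\infty\leq t^{-1}.
\end{equation}
Define
\begin{equation*}
\Psi(t)=\int_0^te^{-(t-t')\Lambda^{2\alpha}}\mathbb P\dv(b\otimes b-v\otimes v)(t')\,dt' .
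\end{equation*}

\begin{proposition}\label{p4}
We have
\begin{gather*}
\|\Psi\|_2\lesssim t^{3\zeta/2},\qquad|\nabla\Psi-\T(b\otimes b)|_p\lesssim t^{2\ep-1},\\
\|\nabla\Psi\|_\infty\lesssim t^{-\ep/8}|\nabla\Psi|_p+t^{\ep-1}.
\end{gather*}
\end{proposition}

\begin{proof}
In this proof $\delta$ and $\delta'$ are positive numbers that do not depend on $p$ or $\ep$. Write $\Sigma=b\otimes b$. We have $\|\Sigma\|_{m_0}\lesssim1$, and by interpolation $\|v\|_p+\|v\|_\infty\lesssim t^{(\zeta-1)/2}$. Since $\alpha\geq1$ and $t\leq1$, the usual kernel bounds give
\begin{equation*}
\|\Psi\|_2\lesssim\int_0^t\Big((t-t')^{-1/m_0}+(t-t')^{-1/2}\,t'^{\frac{3\zeta-1}2}\Big)dt'\lesssim t^{3\zeta/2}.
\end{equation*}

Let $\Psi_1$ be the contribution of $\Sigma$ from $t'\in(t/2,t)$, and let $\Psi_2=\Psi-\Psi_1$. For $t'<t/2$ we use $\|\Sigma\|_{m_0}\lesssim1$ and $\|v\otimes v\|_1\leq t^{2\zeta}$. For $t'>t/2$ we use the bound on $v\cdot\nabla v$. The result is
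\begin{equation}\label{psi2}
\|\nabla\Psi_2\|_p+\|\nabla\Psi_2\|_\infty\lesssim t^{\frac\zeta2-1}.
\end{equation}

Let $N_R=R^{-\mu}$, let $m\in\{2q,2p\}$, and work at times in $[t/2,t]$. By Proposition \ref{p3} and Lemma \ref{l1}(iii),
\begin{equation*}
|\Delta_{\lambda/R}b|_m\lesssim B_R(N_R/\lambda)^{2\beta}.
\end{equation*}
With Bernstein's inequality, it follows that
\begin{equation}\label{block}
t\,|\Delta_{\lambda/R}\T\Sigma|_p\lesssim\min\{\lambda^{\gamma/4},1,(N_R/\lambda)^{2\beta}\}.
\end{equation}

We also need some continuity in time. Let $h=R^{2\alpha}t^{-3\alpha\delta}$ and $0\leq t-t'\leq h$. Split $b$ at the frequency $t^{-1/(2\beta)-\delta}$. Use the decay just proved on the high part, and the equation for $b$ with $\|u\|_\infty\leq t^{-1/2}$ on the low part. This gives
\begin{equation*}
|b(t)-b(t')|_m\lesssim B_R\big(t^{2\beta\delta}+h\,t^{-\frac1{2\beta}-\delta-\frac12}+h\,t^{-1-2\beta\delta}\big)\lesssim B_Rt^{\delta'}.
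\end{equation*}
The last step holds for small $\delta$, because $(2\alpha-1-\mu)/\gamma>\frac12$ and $2\alpha/\gamma>1$ by \eqref{mu}.

Now
\begin{equation*}
\nabla\Psi_1-\T\Sigma(t)=\int_{t/2}^t\Lambda^{2\alpha}e^{-(t-t')\Lambda^{2\alpha}}\T\big(\Sigma(t')-\Sigma(t)\big)\,dt'-e^{-\frac t2\Lambda^{2\alpha}}\T\Sigma(t).
\end{equation*}
On the block of frequency $\lambda/R$, the semigroup decays like $\exp(-c(t-t')(\lambda/R)^{2\alpha})$. By \eqref{block}, the blocks with $\lambda<t^\delta$ or $\lambda>N_Rt^{-\delta}$ contribute $O(t^{\delta\gamma/4-1}+t^{2\beta\delta-1})$ in the norm $|\cdot|_p$. There remain $O(\log(1/t))$ blocks. For each of them, the times $t-t'\leq h$ contribute $O(t^{\delta'-1})$, and everything else carries a factor $\exp(-ct^{-\alpha\delta})$. Together with \eqref{psi2}, this proves the second estimate, provided $\ep_0$ is small and then $p$ is large.

Finally, split $\nabla\Psi$ at $\lambda=N_R/t$. Bernstein's inequality, \eqref{psi2} and \eqref{block} give
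\begin{equation*}
\|\nabla\Psi\|_\infty\lesssim(N_R/t)^{2/p}\big(|\nabla\Psi|_p+t^{2\beta-1}\big)+t^{\frac\zeta2-1}.
\end{equation*}
For large $p$ we have $(N_R/t)^{2/p}\leq t^{-\ep_0/16}\leq t^{-\ep/8}$, and the third estimate follows.
\end{proof}

\medskip
\noindent\textit{Proof of Theorem 1.1.}
For admissible $u$ and for $v$ as in \eqref{v}, put $f=\Psi-\Lo u$. By Propositions \ref{p3} and \ref{p4}, the profile of $\nabla f-\T H_1$ is $o(1)$ in $L^p$. By Lemma \ref{l3},
\begin{equation}\label{high}
t^{1-\ep}|\omega(I-\Pi)\T H_1|_p\leq(C\Gamma^{-1/2}+C_\Gamma\Omega^{-\gamma/4})\rho+o(1).
\end{equation}
Fix $\Gamma$ and then $\Omega$ so that the bracket is at most $\frac18$ and Proposition \ref{p1} holds. Then fix $\rho$ so small that, for every $K$ and all sufficiently small $T$,
\begin{equation}\label{small}
[H_1]_1\leq1,\qquad\|\mathcal Rf\|_\Y\leq1 .
\end{equation}

\emph{A compact set of profiles.} We measure profiles in the norm $\|\omega\,\cdot\|_{L^p(dz)}$. Let $\mathsf C_0\subset\mathcal V$ be a compact, convex, symmetric set containing the profiles of $\nabla\Pi\Lo\tilde u+\Pi\T H$ for all $\|\tilde u\|_\Y\leq2$ and all even $H$ with $[H]_1\leq1$. It exists by Proposition \ref{p1}.

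For a compact convex set $\mathsf C\subset\mathcal V$, let $\mathfrak F(\mathsf C)$ be the closed convex hull of all profiles of $\nabla\Lo_1u$, where $u$ ranges over the fields whose gradients have profiles in $\mathsf C$. By self-similarity this set does not depend on $T$. It is compact: the pair $t^{-\ep}(E,M)$ is an integral over $\tau'>0$ of $e^{-\ep\tau'}e^{\tau'\mathcal D}$ applied to elements of $\mathsf C\times\{0\}$, and so it stays in a compact set. By Proposition \ref{p1}, the radius of $\mathfrak F(\mathsf C)$ about $0$ is at most half that of $\mathsf C$. Therefore
\begin{equation*}
\mathsf C=\sum_{n\geq0}\mathfrak F^n(\mathsf C_0)
\end{equation*}
is compact and convex. Approximating $\mathsf C$-valued functions by finitely-valued ones, we see that $\mathfrak F(\mathsf C)+\mathsf C_0\subset\mathsf C$.

\emph{The fixed point.} Let $\mathcal Z$ be the set of pairs $(u,v)$ of continuous, odd, divergence-free fields on $\R^2\times(0,T]$ with the following properties:
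\begin{enumerate}
\item[(a)] $u$ satisfies the first line of \eqref{adm}, and $v$ satisfies \eqref{v};
\item[(b)] every profile of $\nabla u$ lies within distance $\rho$ of $\mathsf C$.
\end{enumerate}
This set is non-empty, convex, and closed under locally uniform convergence. The set $\mathsf C$ is covered by finitely many balls of radius $\rho$ with centers in $C_c^\infty$. Hence there is a $K$, independent of $T$, for which every such $u$ is admissible. From here on, constants may depend on all parameters except $T$.

For $\sigma\in[-1,1]$ define a map $(u,v)\mapsto(u',v')$ by
\begin{equation*}
\tilde u=\sigma u^\sharp+\mathcal Rf,\qquad u'=\Psi+\Pi\Lo(\tilde u-u),\qquad v'=\Psi .
\end{equation*}
By \eqref{small}, $\|\tilde u\|_\Y\leq2$. We can write
\begin{equation*}
\nabla u'=\nabla\Lo_1u+\big(\nabla\Pi\Lo\tilde u+\Pi\T H_1\big)+(I-\Pi)\T H_1+(\nabla f-\T H_1).
\end{equation*}
The profiles of the first term lie within $\rho/2$ of $\mathfrak F(\mathsf C)$, and those of the second lie in $\mathsf C_0$. By \eqref{high}, the profiles of the last two terms have norm at most $\rho/8+o(1)$. Thus (b) holds for $u'$ when $T$ is small.

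Since $|\nabla\Psi|_p\lesssim t^{\ep-1}$, Proposition \ref{p4} and Bernstein's inequality give
\begin{gather*}
\|\nabla u'\|_\infty+\|\nabla v'\|_\infty\lesssim t^{\frac{7\ep}8-1},\qquad\|v'\|_2\lesssim t^{3\zeta/2},\\
\|u'\|_\infty\lesssim t^{\frac{\zeta-1}2}+Rt^{\ep-1}.
\end{gather*}
As $\gamma<2$, property (a) also holds for small $T$. So the map sends $\mathcal Z$ into itself.

Its image is locally bounded and locally Lipschitz in $x$, uniformly. On each interval $[t_0,T]$ with $t_0>0$, the derivative $\partial_t\Psi$ is bounded in a negative Sobolev space, and $\Pi\Lo(\tilde u-u)$ is uniformly Lipschitz in time. By the Arzel\`a--Ascoli theorem, the image is precompact.

To check continuity, let $(u_n,v_n)\to(u,v)$ in $\mathcal Z$. The Aubin--Lions lemma and uniqueness for the linear equation for $a$ give $b_n\to b$ in $L^2_{\rm loc}(\R^2\times[0,T])$. With the uniform $L^{m_0}$-bounds on the stresses, this implies $\Psi_n\to\Psi$ in distributions, and hence locally uniformly. Then $\nabla f_n(t)\rightharpoonup\nabla f(t)$ in $L^p$ for every $t$. Proposition \ref{p2} and precompactness give $u_n'\to u'$.

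The Schauder--Tychonoff theorem now provides a fixed point $(u,v)$. For it,
\begin{equation*}
\tilde u-\Psi=\Lo(\tilde u-u),\qquad u-\Psi=\Pi\Lo(\tilde u-u).
\end{equation*}
Subtracting gives $\tilde u-u=\Lo_1(\tilde u-u)$, so $\tilde u=u$ by Proposition \ref{p1}. Hence $u=v=\Psi$, and $(u,b)$ solves \eqref{mhd} on $(0,T]$.

\emph{Conclusion.} We have $\|u(t)\|_2\leq t^\zeta$, $b\in C([0,T];L^2)$ with $b(0)=b_0$, and $\nabla u\in L^1(0,T;L^\infty)$. On each $[t_0,T]$ with $t_0>0$, the tensor $b\otimes b-u\otimes u$ is bounded in $L^2$. The linear energy identities for the two equations are therefore valid, and $u\in C([t_0,T];L^2)$. Their sum is \eqref{energy} with equality, and we may let $t_0\to0$. We continue $(u,b)$ beyond $T$ by any Leray--Hopf solution with data $(u,b)(T)$.

Finally, $f=u-\Lo u$, so that
\begin{equation*}
\sigma u^\sharp=u-\mathcal R(u-\Lo u).
\end{equation*}
Thus $u|_{[0,T]}$ determines $\sigma$, and different values of $\sigma\in[-1,1]$ give different solutions. \qed

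\section{Proof of Theorem 1.2}

Let $(u_1,b_1)$ and $(u_2,b_2)$ be Leray--Hopf solutions with the same data. Put $w=u_1-u_2$ and $h=b_1-b_2$. Choose $0<\delta<2(\alpha+\beta-2)$, and let $m=2\beta/(2\beta-1)$. On an interval $[0,T]$ with $T\leq1$, set
\begin{equation*}
X=\|w\|_{L^m_tH^{1+\delta}},\qquad Y=\|h\|_{L^\infty_tL^2}+\|h\|_{L^2_tH^\beta}.
\end{equation*}
Constants may depend on the energy. By interpolation, the energy class controls the norms of $L^{2m}_tH^{\beta-1/2}$ and $L_t^{2\beta/(1-\beta)}H^{1-\beta}$. By Sobolev embedding,
\begin{equation*}
\|fg\|_{H^{2\beta-2}}\lesssim\|f\|_{H^{\beta-1/2}}\|g\|_{H^{\beta-1/2}} .
\end{equation*}

We first estimate $w$. It is given by Duhamel's formula with the stress
\begin{equation*}
\Sigma=h\otimes b_1+b_2\otimes h-w\otimes u_1-u_2\otimes w ,
\end{equation*}
which belongs to $L^m_tH^{2\beta-2}$. The operator $e^{-\nu t\Lambda^{2\alpha}}\mathbb P\dv$ maps $H^{2\beta-2}$ to $H^{1+\delta}$ with norm $\lesssim t^{\delta'-1}$, where
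\begin{equation*}
\delta'=1-\frac{4-2\beta+\delta}{2\alpha}>0 .
\end{equation*}
So $X$ is finite. Using $\|w\otimes u_i\|_2\lesssim\|w\|_{H^{1+\delta}}\|u_i\|_2$, we get
\begin{equation}\label{X}
X\lesssim T^{\delta'}(X+Y).
\end{equation}

Next, $h$ solves
\begin{equation*}
\partial_th+(u_1\cdot\nabla)h-(h\cdot\nabla)u_1+\eta\Lambda^{2\beta}h=\nabla^\perp(w\cdot b_2^\perp).
\end{equation*}
Multiplication by an $H^{1+\delta}$ function is bounded on $H^{1-\beta}$, and $\frac1m+\frac{1-\beta}{2\beta}=\frac12$. Hence the right side has $L^2_tH^{-\beta}$-norm $\lesssim X$. Since $\beta>2-\alpha$,
\begin{equation*}
\int|\nabla u_1||h|^2\leq\|\nabla u_1\|_{\frac2{2-\alpha}}\|h\|_2\|h\|_{\frac2{\alpha-1}}\lesssim\|\Lambda^\alpha u_1\|_2\|h\|_2\|h\|_{H^\beta}.
\end{equation*}
The same exponents allow us to mollify the equation and pass to the limit by the commutator lemma of \cite{DL}. So the energy identity holds for $h$, and Gronwall's inequality gives $Y\lesssim X$.

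Inserting this in \eqref{X}, we find $X=Y=0$ for a time $T$ that depends only on the energy. Iteration completes the proof. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{l1}}
By regularization we may assume that all functions are smooth. The field $f=\nabla a$ solves
\begin{equation*}
\partial_tf+u\cdot\nabla f+\Lambda^{2\beta}f=-\nabla u^Tf+\nabla g .
\end{equation*}
Convexity gives the pointwise inequality $m|f|^{m-2}f\cdot\Lambda^{2\beta}f\geq\Lambda^{2\beta}|f|^m$ (cf. \cite{CC}), and (i) follows.

For (iv), the same inequality shows that $y=\|Wf\|_m^m$ satisfies
\begin{equation*}
y'\leq m\|\nabla u\|_\infty y+my^{1-\frac1m}\|W\nabla g\|_m+\big(\|u\cdot\nabla W^m\|_\infty+\|\Lambda^{2\beta}W^m\|_\infty\big)\|f\|_m^m .
\end{equation*}
We conclude by (i) and Gronwall's inequality.

For (ii) and (iii) we use a nonlinear lower bound of the type found in \cite{CV}. Symmetrizing the singular integral gives
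\begin{equation*}
\int|f|^{m-2}f\cdot\Lambda^{2\beta}f\gtrsim\iint\frac{|f(x)-f(y)|^m}{|x-y|^{2+2\beta}}\,dx\,dy=:J .
\end{equation*}
Comparing $f=\nabla a$ with its mollification at scale $h$, we get
\begin{equation*}
\|f\|_m\lesssim(h^{2\beta}J)^{1/m}+h^{-1}\|a\|_m .
\end{equation*}
Optimizing in $h$ yields $J\gtrsim\|f\|_m^{m+2\beta}\|a\|_m^{-2\beta}$. Thus
\begin{equation*}
\frac d{dt}\|f\|_m+c\,\|f\|_m^{1+2\beta}\|a\|_m^{-2\beta}\leq\|\nabla u\|_\infty\|f\|_m+\|\nabla g\|_m ,
\end{equation*}
and integration over $[t/2,t]$ gives (ii).

For $\Delta_\lambda f$ the same lower bound reads $J\gtrsim\lambda^{2\beta}\|\Delta_\lambda f\|_m^m$. Also, $\|[u\cdot\nabla,\Delta_\lambda]f\|_m\lesssim\|\nabla u\|_\infty\|f\|_m$. Hence
\begin{equation*}
\frac d{dt}\|\Delta_\lambda f\|_m+c\lambda^{2\beta}\|\Delta_\lambda f\|_m\lesssim\|\nabla u\|_\infty\|f\|_m .
\end{equation*}
Integrating over $[t/2,t]$ gives (iii) whenever $\|\nabla u(t')\|_\infty\lesssim1/t'$. This additional bound is to be understood as a hypothesis of (iii). It holds by \eqref{adm} in the only place where (iii) is used, the proof of Proposition \ref{p4}.

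\subsection{Proof of Lemma \ref{l2}}
For $\lambda>0$ put
\begin{equation*}
\tilde W_j=\frac{W_j}{\lambda+|\nabla\phi_j|^2},\qquad f_\lambda=\operatorname{Re}\sum_j\tilde W_je^{i\phi_j}.
\end{equation*}
Then $(\lambda-\Delta)f_\lambda=f-g_\lambda$, where
\begin{equation*}
g_\lambda=\operatorname{Re}\sum_j\big(2i\nabla\phi_j\cdot\nabla\tilde W_j+i\tilde W_j\Delta\phi_j+\Delta\tilde W_j\big)e^{i\phi_j}.
\end{equation*}
The hypotheses give
\begin{equation*}
|g_\lambda|+k^{-1}|\nabla g_\lambda|\lesssim B_0\,\vartheta\,\frac{k^2}{\lambda+k^2}.
\end{equation*}
We insert $(\lambda-\Delta)^{-1}f=f_\lambda+(\lambda-\Delta)^{-1}g_\lambda$ in the formula
\begin{equation*}
\Lambda^{2\beta}f=\frac{\sin\pi\beta}{\pi}\int_0^\infty\lambda^{\beta-1}\big(f-\lambda(\lambda-\Delta)^{-1}f\big)\,d\lambda .
\end{equation*}
The terms $f-\lambda f_\lambda$ integrate to $\operatorname{Re}\sum_j|\nabla\phi_j|^{2\beta}W_je^{i\phi_j}$. Therefore
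\begin{equation*}
g=-\frac{\sin\pi\beta}{\pi}\int_0^\infty\lambda^\beta(\lambda-\Delta)^{-1}g_\lambda\,d\lambda .
\end{equation*}
The kernel $\Gamma_\lambda$ of $(\lambda-\Delta)^{-1}$ is positive and has mass $1/\lambda$. The claim follows with $\Phi=\int_0^\infty\lambda^\beta(1+\lambda)^{-1}\Gamma_\lambda\,d\lambda$, which is integrable because $0<\beta<1$.

\subsection{Proof of Lemma \ref{l3}}
The symbol of $\T$ is homogeneous of degree $2-2\alpha\leq0$. Bernstein's inequality gives
\begin{equation*}
\|P_{\leq1/\Omega}\T G\|_p\lesssim\Omega^{-\iota}\|G\|_q .
\end{equation*}
The operator $\T_\Omega=(I-P_{\leq\Omega})\T$ satisfies Mikhlin's condition uniformly in $\Omega\geq1$, so it is uniformly bounded on $L^p$. Taking $\Omega=1$ proves the first estimate.

Away from the origin, the kernel of $\T_\Omega$ is $O(|x|^{-2}(1+\Omega|x|)^{-2})$. Hence the commutator $[\omega,\T_\Omega]$ has norm $\lesssim\Omega^{-1}\|\nabla\omega\|_\infty$ on $L^p$. Writing $\omega\T_\Omega G=\T_\Omega(\omega G)+[\omega,\T_\Omega]G$ proves the second estimate.

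\end{document}
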